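\documentclass[reqno]{amsart}
\usepackage{amsmath, amssymb, amsfonts}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem{define}{Definition}
\newtheorem{example}{Example}
\newtheorem*{problem}{Problem}
\newtheorem{claim}{Claim}
\newcommand{\CC}{\mathbb C}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[The local Greene--Krantz conjecture]{On the local Greene--Krantz conjecture and tangential holomorphic vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be a boundary point of a bounded domain in $\CC^2$. Suppose that the boundary is smooth near $p$ and that $p$ lies on no closed analytic disc in the boundary. We prove that if an automorphism orbit accumulates at $p$, then $p$ is of finite type. We assume no pseudoconvexity, no regularity of the rest of the boundary, and no boundary extension of the automorphisms. In $\CC^n$ we reduce the corresponding question to the study of tangential holomorphic vector fields vanishing at $p$.
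\end{abstract}
\maketitle

\section{Introduction}

A boundary point $p$ of a bounded domain $\Omega\subset\CC^n$ is an \emph{orbit accumulation point} if $\varphi_j(x_0)\to p$ for some $x_0\in\Omega$ and some sequence $\varphi_j\in\Aut(\Omega)$. The germ of $\partial\Omega$ at such a point often determines the whole domain. If the germ is strictly pseudoconvex, then $\Omega$ is biholomorphic to the ball \cite{W,R}. If $n=2$ and the germ is pseudoconvex and of finite type in the sense of D'Angelo \cite{D}, then $\Omega$ is biholomorphic to a homogeneous polynomial model \cite{BP,Ber}.

Greene and Krantz \cite{GK} conjectured that the orbit accumulation points of a smoothly bounded domain are always of finite type; see the survey \cite{IK}. The theorems of Rosay and Berteloot use only the germ at $p$, so one would like a local statement here too. The bidisc shows that analytic discs in the boundary must then be excluded.

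\begin{problem}
Suppose that $\partial\Omega$ is smooth near an orbit accumulation point $p$ and contains no analytic disc at $p$. Must $p$ be of finite type?
\end{problem}

Kim and Krantz \cite{KK} excluded accumulation at convex exponentially flat points in $\CC^2$, and Liu \cite{L} considered a further class of locally convex points. For smoothly bounded domains, S.-Y. Kim \cite{K} treated hyperbolic accumulation points, and Zimmer \cite{Z} treated non-tangential accumulation in convex domains.

Another approach starts from a one-parameter group that extends to the boundary and studies its generator. This is a holomorphic vector field $H$ vanishing at $p$ and \emph{tangent} to $\partial\Omega$, in the sense that $\re H$ is tangent. Berteloot and Ninh \cite{BN}, Kim and Ninh \cite{KN}, and Ninh \cite{N} carried this out for germs
\begin{equation}\label{germ}
\re z_1+P(z_2)+(\im z_1)\,Q(z_2,\im z_1)=0
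\end{equation}
with $P$ flat at $0$, under additional conditions on $P$ and $Q$. Three obstacles separate such results from the Problem. A sequence of automorphisms need not lie in a one-parameter group. The generator of a group need not extend to the boundary. Finally, some flat germs do carry tangential fields vanishing at $p$, as the examples in \cite{N} show.

We overcome the first two obstacles in every dimension and the third in dimension two. This answers the Problem affirmatively in $\CC^2$, with discs understood to be closed.

The results are stated in Section \ref{S2}. In Section \ref{S3} we construct a vector field from the sequence $\varphi_j$, and in Section \ref{S4} we prove its boundary regularity. Section \ref{S5} contains the proof of Theorem \ref{T2}. In Section \ref{S6} we show that in $\CC^2$ the field must generate a circle action, and Section \ref{S7} excludes this case and proves Theorem \ref{T1}. Three technical lemmas are proved in Appendix A.

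\section{Main results}\label{S2}

Throughout, smooth means $\mathcal C^\infty$-smooth, flat means vanishing to infinite order, $\Delta$ is the unit disc, and $\Pi$ is the open right half-plane.

\begin{define}
We say that $\partial\Omega$ is \emph{disc-free at $p$} if there is no non-constant smooth map $h\colon\overline\Delta\to\partial\Omega$, holomorphic in $\Delta$, with $p\in h(\overline\Delta)$.
\end{define}

\begin{theorem}\label{T1}
Let $\Omega\subset\CC^2$ be a bounded domain whose boundary is smooth near $p$ and disc-free at $p$. If $p$ is an orbit accumulation point, then $p$ is of finite type.
\end{theorem}

In particular, the germs (\ref{germ}) with positive flat $P$ are excluded with no further condition.

\begin{corollary}
Let $P,Q$ be smooth real functions with $Q(0,0)=0$, $P$ flat at $0$, and $P(z_2)>0$ for $z_2\ne0$. If the boundary of a bounded domain in $\CC^2$ is given by (\ref{germ}) near $0$, then no automorphism orbit accumulates at $0$.
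\end{corollary}

\begin{proof}
The origin is of infinite type, so we only check that the germ is disc-free. On the germ, $w=-z_1$ satisfies $|\arg w|\le 2\pi/3$ and vanishes only at $0$. Let $h$ be a small closed disc in the germ with $h(\zeta_0)=0$. Then $w\circ h$ is non-constant, hence open, so $|\zeta_0|=1$. The Hopf lemma for $\re (w\circ h)^{3/4}$ gives $|w\circ h(t\zeta_0)|\ge c(1-t)^{4/3}$ with $c>0$. But $h'(\zeta_0)$ is complex tangential, so $w\circ h(t\zeta_0)=O((1-t)^2)$, a contradiction.
\end{proof}

Berteloot \cite{Ber} proved the following statement for points of finite type. Theorem \ref{T1} replaces that hypothesis by the absence of discs.

\begin{corollary}
In Theorem \ref{T1}, suppose also that $\partial\Omega$ is pseudoconvex near the orbit accumulation point $p$. Then $\Omega$ is biholomorphic to $\{\re z_1+P_0(z_2)<0\}$ for a homogeneous subharmonic polynomial $P_0$ without harmonic terms.
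\end{corollary}

Our second theorem holds in all dimensions. It uses the following notion (cf. \cite{Sl}).

\begin{define}
A locally closed set $S\subset\CC^n$ is a \emph{local maximum set} if no smooth strictly plurisubharmonic function, defined near a point $x\in S$, has a local maximum on $S$ at $x$.
\end{define}

\begin{theorem}\label{T2}
Let $\Omega\subset\CC^n$, $n\ge2$, be a bounded domain whose boundary is smooth near $p$ and disc-free at $p$. If $n\geq3$, assume also that $p$ lies in no local maximum set contained in $\partial\Omega$. If $p$ is an orbit accumulation point of infinite type, then $\Omega$ carries a non-trivial complete holomorphic vector field which is smooth up to the boundary near $p$, is tangent to $\partial\Omega$ there, and vanishes at $p$.
\end{theorem}

The absence of discs forces $\varphi_j$ to converge to the constant map $p$. This weaker property does not suffice in Theorem \ref{T1}.

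\begin{example}
Map the convex domain $\{\re W>e^{2\re Z}\}$ by $w=W$, $z=\sqrt W(\frac12\log W-Z)$ onto
$$
\Omega_0=\big\{(z,w)\in\CC\times\Pi:\ \re w>|w|\exp\big(-2\re(z/\sqrt w)\big)\big\}.
$$
Near $p=(1,0)$ the right-hand side is smooth for $\re w\geq0$ and flat along $w=0$. Thus $p$ is a smooth boundary point of infinite type. Since $|\arg z|<3\pi/4$ on $\Omega_0$, the map $\big((1+z)^{-1},(1+w)^{-1}\big)$ makes $\Omega_0$ bounded, and it is biholomorphic near $p$. In the coordinates $(z,w)$, the automorphisms
$$
(Z,W)\mapsto\big(Z-t+it,\ e^{-2t}W+i/(2t^2)\big)
$$
converge to the constant $p$ as $t\to+\infty$.
\end{example}

\begin{remark}
We do not prove finite type for $n\ge3$. For $n=2$ we leave open the case where $p$ lies on the edge of a boundary disc but in the interior of none.
\end{remark}

\begin{remark}[Notation]
At a smooth boundary point we use coordinates $x=(z,w)\in\CC^{n-1}\times\CC$ in which $\Omega$ is locally $\{r>0\}$, where
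$$
r=\re w-f(z,s),\qquad s=\im w,\qquad f(0)=0,\quad df(0)=0.
$$
Put $e=(0,1)$. For each $\kappa>0$ we have
\begin{equation}\label{cone}
x+\xi\in\Omega\quad\text{if } x\in\overline\Omega,\ \re\xi^w>\kappa|\xi|,\text{ and $x,\xi$ are small enough.}
\end{equation}
Superscripts $z,w$ denote components, and a prime on a map denotes its Jacobian matrix. The symbols $\lesssim$ and $\approx$ mean inequality and equality up to positive constant factors. We use H. Cartan's theorems on automorphisms of bounded domains \cite{Na} freely.
\end{remark}

\section{Positive holomorphic vector fields}\label{S3}

In this section and the next, $\Omega\subset\CC^n$ is any bounded domain.

\begin{define}
A holomorphic vector field $X$ on $\Omega$ is \emph{positive} if its complex flow $g_\tau=\exp(\tau X)\colon\Omega\to\Omega$ is defined for all $\tau$ with $\re\tau\ge0$.
\end{define}

In this case the maps $g_{it}$, $t\in\mathbb R$, are automorphisms, so $iX$ is complete. If $X$ is smooth up to a piece of the boundary, then $iX$ is tangent to that piece and
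\begin{equation}\label{pos}
Xr\ \text{ is real and non-negative on }\partial\Omega.
\end{equation}

\begin{lemma}\label{Lcone}
Let $X$ be a holomorphic vector field on $\Omega$. Let $S_k(\tau,x)$ be holomorphic maps into $\Omega$, locally biholomorphic in $x$, and defined near any given compact subset of $\Pi\times\Omega$ for large $k$. Suppose that on each compact subset of $\Omega$ we have $S_k(\tau,\cdot)\to\exp(\tau X)$ for small $\tau$. Then $X$ is positive.

The positive fields form a closed convex $\Aut(\Omega)$-invariant cone in a finite-dimensional real vector space.
\end{lemma}

\begin{proof}
By Vitali's theorem, $S_k$ converges to a map $S\colon\Pi\times\Omega\to\overline\Omega$. By Hurwitz's theorem $S$ is locally biholomorphic in $x$, and hence takes its values in $\Omega$. It continues the local flow of $X$.

For small real $t$, let $\tau\to it$. Then $S(\tau,\cdot)$ converges to $\exp(itX)$ on a fixed ball, so the same argument extends $\exp(itX)$ to a self-map of $\Omega$. The group law holds by the identity theorem, and so $X$ is positive.

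Applying this to the flows of a convergent sequence of positive fields gives closedness. Applying it to $\big(\exp(\tau X/k)\circ\exp(\tau Y/k)\big)^k$ gives convexity. Invariance is clear, and the dimension is finite because $\Aut(\Omega)$ is a Lie group.
\end{proof}

In the scaling method, one-parameter groups arise as translations of a limit domain \cite{BP,F}. The next lemma obtains their generator without constructing a limit domain. Its proof adapts Cartan's construction of infinitesimal automorphisms.

\begin{lemma}\label{Lexist}
Suppose that $\varphi_j\in\Aut(\Omega)$ converge to a constant $p$ and that $\partial\Omega$ is smooth near $p$. After passing to a subsequence, there are $c_j>0$ and a positive field $X\not\equiv0$ such that, locally uniformly,
\begin{equation}\label{lim}
c_j\,\varphi_j'(x)^{-1}\xi\longrightarrow \xi^w X(x)\qquad(x\in\Omega,\ \xi\in\CC^n).
\end{equation}
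\end{lemma}

\begin{proof}
Fix a closed ball $B\subset\Omega$. Choose $c_j$ so that $A_j=c_j(\varphi_j')^{-1}$ has supremum norm $1$ on $B$; then $c_j\to0$. Put
$$
S_j(\xi,x)=\varphi_j^{-1}\big(\varphi_j(x)+c_j\xi\big).
$$
This is the time-one map of the field $A_j\xi$.

Let $K\subset\Omega$ be compact and let $\xi$ range over the cone $\re\xi^w>|\xi|/2$, with $|\xi|\le1$. By (\ref{cone}), for large $j$ the maps $S_j(\xi,\cdot)$ are defined on a connected neighborhood of $K\cup B$. They are bounded, and for small $\xi$ they are within $|\xi|$ of the identity on $\frac12B$. By the two-constants theorem they tend to the identity near $K$ as $\xi\to0$, uniformly in $j$. So $\|S_j'(\xi,\cdot)-I\|\le1/2$ on $K$ when $|\xi|\le\varepsilon_K$. The formula
$$
S_j(\xi,x)-x=\Big(\int_0^1S_j'(t\xi,x)\,dt\Big)A_j(x)\xi
$$
now bounds $A_j$ on $K$. Thus a subsequence converges to some $A\not\equiv0$.

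By Lemma \ref{Lcone}, applied to $S_j(\tau\xi,x)$, the field $A\xi$ is positive whenever $\xi^w>0$. By closedness it is also positive when $\xi^w=0$. In that case $-A\xi$ is positive too, so $A\xi=0$ by Liouville's theorem. Take $X=Ae$.
\end{proof}

\begin{lemma}\label{Lgrowth}
Let $X\not\equiv0$ be positive. Near any smooth boundary point there is $N$ such that
$$
|X|+|X'|\lesssim r^{-N},\qquad |g_\tau-\id|\lesssim|\tau|\,r^{-N}\quad(\re\tau\ge0).
$$
Moreover, $X$ is not flat at that point.
\end{lemma}

\begin{proof}
Let $d$ be the diameter of $\Omega$ and put
$$
\Lambda(x)=\sup_{k\ge1}\Big(\frac{|\partial_\tau^kg_\tau(x)|_{\tau=0}}{k!\,d}\Big)^{1/k}.
$$
Summing the Taylor series gives $|g_\tau(x)-x|\le2d|\tau|\Lambda(x)$ when $|\tau|\Lambda(x)\le1/2$. For the other $\tau$ with $\re\tau\ge0$ this bound is trivial. For $t>0$, Cauchy's estimates give two facts:
\begin{itemize}
\item[(a)] $\Lambda\circ g_t\le1/t$;
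\item[(b)] if one of $\Lambda(x)$, $\Lambda(g_tx)$ is at most $L$ and $t\le1/(4L)$, then both are at most $4L$.
\end{itemize}

Suppose that $B(x,4\varrho)\subset\Omega$ and $\Lambda\le L$ on $B(x,\varrho)$. Take $t=1/(64L)$. Then $t\Lambda\circ g_t$ is at most $1$ on $B(x,4\varrho)$ and at most $1/16$ on $B(x,\varrho)$. The three-circles theorem, applied to each term of the supremum, bounds it by $1/4$ on $B(x,2\varrho)$. By (b), $\Lambda\le 64L$ on $B(x,2\varrho)$.

Use this in both directions along a chain of $O(\log(1/r(x)))$ balls joining $x$ to a fixed interior ball. For some $N$ and a small $c>0$ we get
$$
r(x)^N\lesssim\sup_{B(x,c\,r(x))}\Lambda\lesssim r(x)^{-N}.
$$
The upper bound gives the stated estimates, after increasing $N$. If $X$ were flat at $0$, then for every $k$ its flow from $B(\delta e,c\delta)$ would exist for $|\tau|\lesssim\delta^{-k}$. This would give $\Lambda\lesssim\delta^k$ on that ball, contradicting the lower bound.
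\end{proof}

\section{Boundary regularity of positive vector fields}\label{S4}

\begin{proposition}\label{Preg}
Let $X$ be positive. Let $S$ be the set of smooth points of $\partial\Omega$ near which $X$ is not smooth up to the boundary. Then $S$ is a local maximum set.
\end{proposition}

We need a quantitative reflection principle at strictly pseudoconvex points. It is proved in Appendix A.2.

\begin{lemma}\label{Lrefl}
Let $X$ be positive. Fix a small coordinate neighborhood of a smooth boundary point, and $N$ as in Lemma \ref{Lgrowth}. There is $c>0$ with the following property. Suppose that all eigenvalues of the Levi form at a boundary point $y$ of this neighborhood are at least $\varrho\in(0,1)$. Then there is a holomorphic map $\tilde X$ on $\{|t|<c\varrho\}$ such that $|\tilde X|\lesssim\varrho^{-N-1}$ and, for every $l$,
$$
|X(y+te)-\tilde X(t)|\le C_l\,\varrho^{\,l}\qquad\text{when } y+te\in\Omega .
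$$
The constants do not depend on $y$ or $\varrho$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{Preg}]
Suppose that a strictly plurisubharmonic function $\psi_0$ has a local maximum on $S$ at $0$. We may assume that $\psi_0(0)=0$, that the maximum is strict on $S\cap\overline B$ for a small open ball $B$ about $0$, and that the complex Hessian of $\psi_0$ is at least the identity on $\overline B$.

Take $\eta>0$ so small that $\psi_0<-2\eta$ on $S\cap\overline B\setminus\frac12B$, and put $\psi=\psi_0+\eta$. One more smallness condition on $\eta$ will appear at the end. The set
$$
O=\{x\in\tfrac12B:\psi<2\eta\}\cup\{x\in\overline B:\psi<-\eta\}
$$
is a relative neighborhood of $S\cap\overline B$. Hence all derivatives of $X$ are bounded on $\Omega\cap\overline B\setminus O$.

Let $K>(4N+4)/\eta$ be arbitrary. Choose an integer $b>2N+2K\max_{\overline B}|\psi|+2$ and put $k=2b$. For small $\varepsilon>0$ write $\ell=\log(1/\varepsilon)$ and set, on $\Omega\cap\overline B$,
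$$
\Psi=\log|\partial_w^kX|+\omega(r)+K\ell\psi,\qquad
\omega(r)=k\log r-b\log\Big(\frac r\varepsilon+\frac\varepsilon r\Big).
$$
Note that $b\le r\omega'(r)\le3b$.

We shall prove that $\Psi\le0$ for all small $\varepsilon$. This suffices. Indeed, taking $\varepsilon=r$ then gives $|\partial_w^kX|\lesssim r^{K\eta/2-k}$ near the boundary in $\{\psi>\eta/2\}$. Since $K$ is arbitrary, Cauchy's estimates and integration in $w$ show that $X$ is smooth near $0$. This contradicts $0\in S$.

\smallskip\noindent
{\bf Step 1. Location of a positive maximum.}
We have $r^k|\partial_w^kX|\lesssim r^{-N}$. By the choice of $b$, it follows that $\Psi<0$ where $r\ge\varepsilon^{1/2}$ or $r\le\varepsilon^2$. In the remaining range of $r$ we have $\Psi\le C-b\ell+K\ell\max|\psi|<0$ outside $O$, and $\Psi\le C+2N\ell-K\eta\ell<0$ on $O\setminus\frac12B$.

So if $\Psi$ is positive somewhere, it attains its maximum at a point $x\in\frac12B$ with $\psi(x)<2\eta$ and $\delta:=r(x)\in[\varepsilon^2,\varepsilon^{1/2}]$. In particular,
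$$
m:=|\partial_w^kX(x)|\ge\delta^{-k}\varepsilon^{2\eta K}.
$$

The complex Hessian of $\Psi$ at $x$ is non-positive, and $\log|\partial_w^kX|$ is plurisubharmonic. Testing on vectors annihilated by $\partial r$, we find that the Levi form of $\partial\Omega$ at $y=x-\delta e$ is at least
$$
\varrho=K\ell\delta/(3b).
$$

\smallskip\noindent
{\bf Step 2. Reflection.}
Let $\tilde X$ be given by Lemma \ref{Lrefl}. Define $\nu$ by $2r_w(x)\nu=1$, and put
$$
h(W)=m^{-1}\tilde X^{(k)}(\delta+\delta\nu W),\qquad |W|\le R:=c'K\ell/b .
$$
Here $c'>0$ is independent of $\eta$, $K$ and $b$. As $\varepsilon\to0$ we have $R\to\infty$ and $|h(0)|\to1$. Also $|h|\lesssim\varrho^{-N-1-k}/m$, so $|h|\le\varepsilon^{-3\eta K}$.

On the chord $\re W=3$ we have $r(x+\delta\nu We)=4\delta+o(\delta)$, and $K\ell\psi$ differs by $o(1)$ from its value at $x$. Since $\Psi$ is maximal at $x$, we get $|h|\le2^{-b}$ on this chord.

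In the domain $\{|W|<R,\ \re W<3\}$, the circular part of the boundary has harmonic measure $O(1/R)$ at $0$. Therefore
$$
\log|h(0)|\le-\frac b2+\frac CR\,3\eta K\ell=-\frac b2+C'\eta b,
$$
with $C'$ independent of $\eta$, $K$ and $b$. If $\eta<1/(4C')$, this contradicts $|h(0)|\to1$.
\end{proof}

\begin{lemma}\label{Ltwo}
Let $S$ be a local maximum set in a smooth real hypersurface $M=\{r=0\}\subset\CC^2$. Then a complex curve contained in $M$ passes through each point of $S$.
\end{lemma}

\begin{proof}
The Levi form vanishes on $S$. Otherwise one of the functions $\pm r+Cr^2$ would be strictly plurisubharmonic near a point of $S$ and constant on $S$.

Suppose that a smooth function $h$ has a local maximum on $S$ at $x$, with $h(x)=0$. Then $dh(x)$ annihilates the complex tangent line. Otherwise $h+C(h^2+r^2)$ would be strictly plurisubharmonic, with the same local maximum. By Bony's theorem \cite{Bo}, $S$ is therefore locally invariant under the flows of all complex tangential vector fields.

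So $S$ contains the local orbit of each of its points under these flows. By Sussmann's theorem \cite{Su}, such an orbit is an immersed submanifold whose tangent spaces contain the complex tangent lines. It is either a complex curve or an open subset of $M$. In the second case it is Levi-flat, hence foliated by complex curves.
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{S5}

From now on, $\Omega$ and $p=0$ satisfy all hypotheses of Theorem \ref{T2}, including that $p$ is an orbit accumulation point of infinite type. By Cartan's theorem every limit of the $\varphi_j$ maps into $\partial\Omega$. As $\partial\Omega$ is disc-free at $p$, it follows that $\varphi_j\to p$ locally uniformly. By Proposition \ref{Preg} and Lemma \ref{Ltwo}, every positive field is smooth up to the boundary near $p$.

We first record a consequence of Hartogs' argument. Let $d_e(x)$ be the distance from $x$ to $\partial\Omega$ within the line $x+\CC e$. Since $f_s=O(|x|)$,
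\begin{equation}\label{de}
d_e\ge r\,(1-C|x|^2-Cr).
\end{equation}
Let $h$ map a closed Jordan domain holomorphically into $\Omega$ near $p$. Suppose that $0$ is an interior point and $h(0)=\delta e$, and let $\varpi$ be the harmonic measure at $0$. Then
\begin{equation}\label{hart}
\int\log (d_e\circ h)\,d\varpi\le\log\delta .
\end{equation}
Indeed, if $F$ is holomorphic on $\Omega$ and $|F|\le1$, then $\frac1k\log|\partial_w^kF/k!|$ is plurisubharmonic and at most $-\log d_e$. If (\ref{hart}) failed, it would also fail for small translates of $h$. The Taylor series of $F$ in $w$ at points near $\delta e$ would then extend $F$ to a fixed neighborhood of $p$, with uniform bounds. So the derivatives of $\varphi_j^{-1}$ would be bounded near $p$. This contradicts $\varphi_j'\to0$.

\begin{claim}\label{c1}
If $h_k\colon\Delta\to\Omega$ are holomorphic and $h_k(0)\to p$, then $h_k\to p$ locally uniformly.
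\end{claim}

\begin{proof}[Proof of the claim]
Suppose that $h\colon\Delta\to\overline\Omega$ is a non-constant limit. As $\partial\Omega$ is disc-free at $p$, there is a small circle about $0$ on which $r\circ h\not\equiv0$. By (\ref{de}), the mean of $\log\big(d_e(h+\delta e)/\delta\big)$ over this circle tends to $+\infty$ as $\delta\to0$. This contradicts (\ref{hart}).
\end{proof}

\begin{claim}\label{c2}
If $X$ is positive and $X^w(p)=0$, then $X(p)=0$.
\end{claim}

\begin{proof}[Proof of the claim]
Suppose that $X(p)\neq0$. Then $\tau\mapsto g_\tau(p)$ is a non-constant holomorphic half-disc in $\overline\Omega$, smooth up to its diameter. It cannot lie in $\partial\Omega$. Since $g_{i\sigma}$ preserves the boundary for real $\sigma$, we have $g_\varrho(p)\in\Omega$ for some small $\varrho>0$.

By (\ref{pos}), $Xr$ has a minimum on $\partial\Omega$ at $p$. Hence $Xr=O(|x|^2+r)$ and $\re Xr\ge-Cr$. Put $x=\delta e$ and $t=\sqrt\delta$. Then $g_{-t}(x)$ is defined and $r(g_{-t}x)=\delta(1+O(t))$. Thus $h(\tau)=g_\tau(x)$ is defined on the half-disc $\{\re\tau\ge-t,\ |\tau+t|\le\varrho\}$, and $r\circ h\gtrsim\delta$ there.

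The derivative of $\log r$ along the flow $g_{i\sigma}$ is smooth up to the boundary. So on the diameter, (\ref{de}) gives
$$
\log\big(d_e(h(-t+i\sigma))/\delta\big)\ge\kappa\sigma-C(t+\sigma^2)
$$
with a real constant $\kappa$. The harmonic measure on the diameter is even in $\sigma$ and has density $O(t/(t^2+\sigma^2))$. The semicircle has measure $O(t)$. A fixed arc near $\tau=\varrho$ has measure $\gtrsim t$, and $d_e\circ h\gtrsim1$ on it. Consequently
$$
\int\log(d_e\circ h/\delta)\,d\varpi\ge ct\log(1/\delta)-Ct>0
$$
for small $\delta$. This contradicts (\ref{hart}).
\end{proof}

Now let $X$ be the field of Lemma \ref{Lexist}. Let $\mathfrak a$ be the real span of the fields $\varphi^*X$, $\varphi\in\Aut(\Omega)$. This space is finite-dimensional, so its elements are smooth on a common neighborhood of $p$ in $\overline\Omega$.

\begin{claim}\label{c3}
Every element of $\mathfrak a$ vanishes at $p$.
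\end{claim}

\begin{proof}[Proof of the claim]
Suppose not. By Claim \ref{c2}, $(\varphi^*X)^w(p)>0$ for some $\varphi$. Replacing $\varphi_j$ by $\varphi_j\circ\varphi$, we may assume that $X^w(p)>0$.

By (\ref{lim}), the operators $T_j=c_j\varphi_j^*$ on $\mathfrak a$ converge to $Y\mapsto Y^w(p)X$. So for large $j$, $T_j$ has a simple dominant positive eigenvalue, with an eigenvector $Y_j\to X$. This eigenvector is a limit of positive multiples of $T_j^kX$, hence is a positive field. Thus $(\varphi_j)_*Y_j=\kappa_jY_j$ with $\kappa_j>0$.

Fix a small $t_0>0$. Let $D$ be a small ball about $g_{t_0}(p)$ in a complex hyperplane transversal to $X$. Let $u$ be the lifetime of the backward real flow of $Y_j$ in $\Omega$. Then
$$
u\circ\exp(\tau Y_j)=u+\re\tau,\qquad u\circ\varphi_j=\kappa_ju .
$$
For large $j$, transversality shows that $u$ is smooth on $D$. It also gives a neighborhood $V$ of $p$ in $\overline\Omega$, independent of $j$, and a function $\tau$ on $V$, close to $t_0$, such that $\pi(x):=\exp(\tau(x)Y_j)x$ lies in $\frac12D$. The map $(\pi,\tau)$ is a smooth coordinate system on $V$, holomorphic in $\Omega$. In these coordinates the boundary is $\{\re\tau=u(\pi)\}$.

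Fix $j$ so large that $\varphi_j(D)\subset V$. The map $a=\pi\circ\varphi_j\colon D\to\frac12D$ is locally biholomorphic, and its iterates converge to an attracting fixed point $y_0$. Since $u\circ a=\kappa_ju+\re(\tau\circ\varphi_j)$, the form $\theta=dd^c(u|_D)$ satisfies $a^*\theta=\kappa_j\theta$.

This forces $\theta$ to be real-analytic (compare \cite{KY}). Choose linear coordinates centered at $y_0$ in which $\|a'\|\le q<1$ near $y_0$, and choose $l$ with $q^l<\kappa_j$. Let $\theta_l$ be the Taylor polynomial of $\theta$ of degree $l$. The form $E=\kappa_j^{-1}a^*\theta_l-\theta_l$ is real-analytic and is $O(|y|^l)$, and
$$
\theta=\lim_{k\to\infty}\kappa_j^{-k}(a^k)^*\theta_l=\theta_l+\sum_{k\ge0}\kappa_j^{-k}(a^k)^*E .
$$
The series also converges when $y$ and $\bar y$ are independent small variables. So $\theta$ is real-analytic near $y_0$, and then on all of $D$ by the functional equation. Hence $u|_D$ is real-analytic.

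Thus $(\partial\Omega,p)$ is smoothly CR equivalent to a real-analytic germ, which is also of infinite type. Such a germ contains a complex curve through its base point \cite{D}. This contradicts the assumption that $\partial\Omega$ is disc-free at $p$.
\end{proof}

The field $H=iX$ has the properties stated in Theorem \ref{T2}. \hfill$\Box$

\section{Positive vector fields vanishing at an infinite type point}\label{S6}

We keep the assumptions of Section \ref{S5} and now let $n=2$.

\begin{proposition}\label{Pzero}
Let $X\not\equiv0$ be any positive field with $X(p)=0$. Then $\lambda:=-\dv X(p)$ is real and positive. The field $X$ vanishes on a complex curve in $\Omega$ which reaches $p$ smoothly and transversally. Moreover, $g_{it}=\id$ exactly when $\lambda t\in2\pi\mathbb Z$.
\end{proposition}

Since $p$ is of infinite type, successive removal of harmonic terms gives a formal curve $w=\gamma(z)$ in $\partial\Omega$. It is unique, being the formal Segre variety of $p$. By a polynomial change of coordinates we can make $\gamma$ and $f(z,0)$ vanish to any prescribed order.

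The flow $g_{it}$ preserves this curve, and $X$ is not flat by Lemma \ref{Lgrowth}. So, with $\hat w=w-\gamma(z)$, there is $j\ge0$ such that the Taylor series of $X$ satisfies
\begin{equation}\label{formal}
Xz=\hat w^j\big(h(z)+O(\hat w)\big),\qquad X\hat w=\hat w^{j+1}\big(\alpha(z)+O(\hat w)\big),\qquad (h,\alpha)\ne(0,0).
\end{equation}

\subsection{Technical lemmas}
The first lemma is a unique continuation statement. It is proved in Appendix A.3.

\begin{lemma}\label{Ldrift}
In (\ref{formal}) we have $h(0)=0$.
\end{lemma}

The second says that self-maps cannot expand the flat direction.

\begin{lemma}\label{Lexp}
Fix $W_0$ with $\re W_0=2$. There is no family of holomorphic maps $G_\delta\colon\Omega\to\Omega$, defined for all small $\delta>0$, such that at the point $(0,\delta W_0)$
$$
G_\delta=O(\delta),\qquad \partial_wG_\delta^z=O(1),\qquad|\partial_zG^z_\delta|\ge10 .
$$
\end{lemma}

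\begin{proof}
Let $D(\delta)$ be the supremum of $|(\phi^z)'(0)|$ over holomorphic maps $\phi\colon\Delta\to\Omega$ with $\phi(0)=\delta e$. It is bounded. Truncations of $\gamma$ show that $D(\delta)\gtrsim\delta^{\epsilon}$ for every $\epsilon>0$. Also, $r\circ\phi>0$ and Taylor's formula give $|(\phi^w)'(0)|\lesssim\delta^{1/2}=o(D(\delta))$.

Suppose that the family exists. Take a disc with $|(\phi^z)'(0)|\ge0.9D(\delta)$. Restrict it to $\frac12\Delta$, translate it by $\delta(W_0-1)e$, and apply $G_\delta$. Restrict again to half the radius, and translate the center to $C\delta e$, where $C$ is a large constant. By Claim \ref{c1} and (\ref{cone}), both translations keep the disc in $\Omega$.

We obtain $D(C\delta)\ge2D(\delta)$ for all small $\delta$. Hence $D(\delta)\lesssim\delta^{\log2/\log C}$, a contradiction.
\end{proof}

We shall also use the following form of the maximum principle. Let $\mathcal R\subset\Pi$ be the square with vertices $\frac12$, $1\pm\frac i2$ and $\frac32$.
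\begin{itemize}
\item[(M)] Holomorphic functions on $\Pi$ that are uniformly bounded on $\partial\mathcal R$ cannot converge on $(0,1)$ to a non-zero multiple of $(1-\sigma)^{-1/l}$, $l\ge1$.
\end{itemize}

\subsection{Proof of Proposition \ref{Pzero}}
By Lemma \ref{Ldrift} we can write $h=cz^{m+1}+\cdots$ and $\alpha=c'z^m+\cdots$, with $m\ge0$ and $(c,c')\ne(0,0)$. Evaluate (\ref{pos}) at boundary points with $|s|=|z|^{m+2}$. The leading term gives $c'(is)^{j+1}z^m\ge0$. Hence
\begin{equation}\label{sign}
c'\ne0\quad\Longrightarrow\quad m=0,\quad j\text{ is odd},\quad c'i^{\,j+1}>0 .
\end{equation}

\begin{claim}\label{c4}
We have $m=0$.
\end{claim}

\begin{proof}[Proof of the claim]
If $m\ge1$, then $c'=0$ and $c\ne0$. Put $z=\varrho Z$, $w=\varrho^{m+2}W$ and $\tau=\sigma\varrho^{-(m+2)j-m}$. As $\varrho\to0$, the equations of the flow converge on bounded sets to
$$
dZ/d\sigma=cW^jZ^{m+1},\qquad dW/d\sigma=0 .
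$$
Start at $(Z_0,1)$, where $mcZ_0^m=1$; this point lies in $\Omega$ for small $\varrho$. The rescaled functions $Z(\sigma)$ are holomorphic on $\Pi$. They converge to $Z_0(1-\sigma)^{-1/m}$ along paths avoiding $\sigma=1$. This contradicts (M).
\end{proof}

We now put $X$ in normal form.

\smallskip\noindent
{\bf Case 1.} {\boldmath $j\ge1$.} For some $b\in\CC$,
\begin{equation}\label{nf1}
X=w^j(cz+bw)\partial_z+c'w^{j+1}\partial_w+O(|x|^{j+2}).
\end{equation}
Under the scaling
\begin{equation}\label{scale}
(z,w)=\delta(Z,W),\qquad\tau=\sigma\delta^{-j},
\end{equation}
the flow converges, with first derivatives, to that of the leading part.

Suppose that $c'=0$. Then the limit flow has $\partial Z/\partial Z_0=\exp(cW_0^j\sigma)$. This is arbitrarily large for suitable $W_0$ and $\sigma$ with $\re W_0=2$ and $\re\sigma\ge0$, which contradicts Lemma \ref{Lexp}. So $c'\ne0$.

\smallskip\noindent
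{\bf Case 2.} {\boldmath $j=0$.} The eigenvalues of $X'(p)$ are $c\ne0$ and $0$. Lemma \ref{Lexp}, with $G_\delta=g_\sigma$, shows that $e^{c\sigma}$ is bounded on $\Pi$. Hence $c=-\lambda<0$.

By the Poincar\'e--Dulac theorem, for any $k$ there are polynomial coordinates in which
\begin{equation}\label{nf2}
X=-z\big(\lambda+\mu w+O(w^2)\big)\partial_z+\beta(w)\partial_w+O(|x|^k).
\end{equation}
They can be chosen so that $r$ keeps the form fixed in Section \ref{S2}. If the formal series $\beta$ is non-zero, we redefine $j\ge1$ and $c'\neq0$ by $\beta=c'w^{j+1}+\cdots$. Then (\ref{pos}), along $z=0$, again shows that $j$ is odd and $c'i^{\,j+1}>0$.

\smallskip
The next two claims exclude Case 1, and Case 2 with $\beta\ne0$.

\begin{claim}\label{c5}
The case $j\ge3$ does not occur.
\end{claim}

\begin{proof}[Proof of the claim]
Choose $W_0\in\Pi$ with $jc'W_0^j=1$. Use the scaling (\ref{scale}), starting from $(0,W_0)$. Follow the real axis from $\sigma=0$ to $\frac12$, and then the upper or the lower sides of $\mathcal R$. In Case 2 we take $k\ge j+2$; the coordinate $z$ then stays $O(\delta^k)$, because $\lambda>0$ and these paths make angles at most $\pi/4$ with the positive real axis.

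In both cases $W$ converges to $W_0(1-\sigma)^{-1/j}$ along these paths and along $(0,1)$. This contradicts (M).
\end{proof}

\begin{claim}\label{c6}
The case $j=1$ does not occur.
\end{claim}

\begin{proof}[Proof of the claim]
Multiplying $X$ by a positive constant, we may assume that $c'=-1$. In Case 1 put $\lambda=0$ and $\mu=-c$.

We first show that $\re\mu=0$. Take $\tau=it$, $t=\sigma/\delta$ with $\sigma$ real, and put $w=\delta W$, $z=\delta e^{-i\lambda t}Z$. The limit flow satisfies
$$
W=\frac{W_0}{1+i\sigma W_0},\qquad \frac{\partial Z}{\partial Z_0}=\Big(\frac W{W_0}\Big)^{\mu}.
$$
With $\re W_0=2$, the ratio $|W/W_0|$ is arbitrarily small for large $\sigma$. It equals $|W_0|/2$ for $\sigma=-\im(1/W_0)$, so it can also be arbitrarily large. Lemma \ref{Lexp} therefore gives $\re\mu=0$.

In Case 1, since $\mu$ is not a positive integer, the formal field $X/\hat w$ has an invariant formal curve $z=\zeta(w)$. We straighten it to high order. Then in both cases
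$$
X^z=-z\big(\lambda+\mu w+O(|x||w|)\big)+O(|x|^6),\qquad X^w=-w^2\big(1+O(|x|)\big)+O(|x|^6).
$$

Fix a small $\varrho>0$. Take $x_1=(0,w_1)$ very close to $p$, with $\im w_1<0$ and $r(x_1)=|w_1|^2$. Follow $g_{-it}(x_1)$, $t\ge0$, as long as
$$
|w|\le\varrho,\qquad|z|\le|w|^3,\qquad r\le|w|^{3/2}.
$$
In this range $\im(1/w)\approx1/|w|$, and $\im(1/w)$ decreases with speed close to $1$. Hence $\int|w|^2dt\lesssim\varrho$. Furthermore,
$$
\frac{d}{dt}\log w=iw+O(|w|^2),\qquad
\frac{dz}{dt}=iz\big(\lambda+\mu w+O(|w|^2)\big)+O(|w|^6).
$$
As $\lambda$ is real and $\mu$ is imaginary, integration gives $|z|\lesssim|w|^5$.

By tangency, $dr/dt$ is a smooth multiple of $r$. Comparing quadratic terms on $z=0$, we find
$$
\frac d{dt}\log r=-2\im w+O(|w|^2)=\frac d{dt}\log|w|^2+O(|w|^2).
$$
So $r\approx|w|^2$. The trajectory therefore continues to a point $y$ with $|y^w|=\varrho$, and $y$ lies in a compact subset of $\Omega$ independent of $x_1$.

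Let $G=g_{it}$ be the automorphism taking $y$ back to $x_1$. Along the trajectory, $\dv X=-\lambda-(\mu+2)w+O(|w|^2)$. Liouville's formula gives $|\det G'(y)|\approx|w_1|^2/\varrho^2$. Now
$$
\det\big(G'(y)\partial_z,\ X(x_1)\big)=\det G'(y)\cdot X^w(y),
$$
where $|X^w(y)|\approx\varrho^2$ and $|X(x_1)|\approx|w_1|^2$. Hence $|G'(y)\partial_z|\gtrsim1$. As $x_1\to p$, this contradicts Claim \ref{c1}.
\end{proof}

Only Case 2 with $\beta=0$ remains. Then $X$ has a formal curve of zeros. By the implicit function theorem, $\{X^z=0\}$ is a graph $\Sigma$ over $w$. It is holomorphic in $\Omega$, smooth up to the boundary, and transversal to it. Its Taylor series is the formal curve of zeros, so $X^w|_\Sigma$ is flat at $p$.

By (\ref{pos}), $X^wr_w$ is real on the boundary arc of $\Sigma$. Choose a function $\chi$, holomorphic on $\Sigma$ near $p$ and smooth up to the arc, with $\im\chi=\arg r_w$ on the arc. After a conformal change of parameter, $e^\chi X^w$ extends across the arc by Schwarz reflection. Being flat at $p$, it vanishes. Thus $X=0$ on $\Sigma$.

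The group $g_{it}$ fixes each $x\in\Sigma\cap\Omega$, so $X'(x)$ is diagonalizable with real eigenvalues. These are $0$ and $\dv X(x)$. The function $\dv X$ is then holomorphic and real on $\Sigma$, hence equal to $-\lambda$. The last assertion follows from Cartan's uniqueness theorem. \hfill$\Box$

\section{Proof of Theorem \ref{T1}}\label{S7}

Suppose that $p$ is of infinite type, so that Sections \ref{S5} and \ref{S6} apply.

\begin{claim}\label{c7}
There is an $\Aut(\Omega)$-invariant positive field $X$ with $X(p)=0$ and $\dv X(p)=-1$.
\end{claim}

\begin{proof}[Proof of the claim]
Let $X_0$ be the field of Lemma \ref{Lexist}. By Claim \ref{c3}, Proposition \ref{Pzero} applies to all the fields $\varphi^*X_0$. They generate circle actions with the same minimal period, so they have the same divergence $-\lambda$ at $p$.

These fields form a bounded subset of $\mathfrak a$. Otherwise a limit of normalized ones would be a non-zero positive field whose value and divergence vanish at $p$, contrary to Proposition \ref{Pzero}. Hence $\Aut(\Omega)$ acts on $\mathfrak a$ through a relatively compact group. Average $X_0/\lambda$ over the closure of this group. The result is positive by Lemma \ref{Lcone}.
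\end{proof}

Averaging the coordinates over the circle action, we obtain coordinates, holomorphic in $\Omega$ and smooth near $p$, in which $X=-z\partial_z$. Then $f=f(|z|,s)$, and $f$ is non-decreasing in $|z|$ by (\ref{pos}).

Let $A$ be the component of $\{X=0\}\subset\Omega$ which equals $\{z=0\}$ near $p$. It is a Riemann surface, closed in $\Omega$. For large $j$ we have $\varphi_j(A)=A$, and any loop in $A$ is carried by some $\varphi_j$ into a small half-disc at $p$. So $A$ is simply connected and, being bounded, biholomorphic to $\Pi$. By Kellogg's theorem and reflection, the uniformizing map is a smooth diffeomorphism up to the boundary near $p$. We use it as the coordinate $w$, with $w(p)=0$. Thus $A=\Pi$, $f(0,s)=0$ and $f\ge0$.

\smallskip
We attach an invariant current to $A$. For $a\in A$, let $v$ be an eigenvector of $X'(a)$ with eigenvalue $-1$. There is a unique germ of holomorphic curve $E$ with
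$$
E(0)=a,\qquad E'(0)=v,\qquad g_\tau E(\zeta)=E(e^{-\tau}\zeta).
$$
Let $R$ be the radius of the largest disc about $0$ to which $E$ extends as a map into $\Omega$. Let $v$ depend holomorphically on $a$ and put $\Phi=-\log R$. A different choice of $v$ changes $\Phi$ by a harmonic function. So $\nu=dd^c\Phi$ is a well-defined current on $A$. Its stabilizer $\Gamma\subset\Aut(\Pi)$ contains $\varphi_j|_A$ for large $j$.

Near $p$ we take $v=\partial_z$. For small $w=t+is\in\Pi$ we then have
$$
R(w)=\sup\{\varrho: f(\varrho,s)<t\}.
$$
Since $\partial\Omega$ is disc-free at $p$, we have $f(\varrho,0)>0$ for $\varrho>0$. Since $p$ is of infinite type and $f$ is rotation invariant, $f(\varrho,0)$ is flat. Therefore
\begin{equation}\label{Phi}
\lim_{w\to0}\Phi(w)=+\infty,\qquad \Phi(t+is)\lesssim\log\frac1t,\qquad\Phi(t)=o\Big(\log\frac1t\Big).
\end{equation}
Both $f$ and $f_{ss}$ are $O(\varrho^2)$, and $f\ge0$. So Taylor's formula gives $|f_s|\lesssim\varrho\sqrt f$. It follows that, near $0$,
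\begin{equation}\label{mono}
\Phi(t'+is')\le\Phi(t+is)\quad\text{whenever}\quad\sqrt{t'}\ge\sqrt t+CR(t+is)\,|s-s'|.
\end{equation}

\begin{claim}\label{c8}
The group $\Gamma$ contains a parabolic one-parameter subgroup.
\end{claim}

\begin{proof}[Proof of the claim]
Write $\varphi_j(1)=\delta_j+is_j\in\Pi$ and put $\Phi_j(W)=\Phi(is_j+\delta_jW)$. The automorphisms $M_j(W)=\varphi_j^{-1}(is_j+\delta_jW)$ of $\Pi$ fix $1$. So we may assume that they converge to some $M\in\Aut(\Pi)$. Then $dd^c\Phi_j=M_j^*\nu\to M^*\nu$.

Fix $\sigma\in\mathbb R$ and a compact rectangle in $\Pi$. On it, (\ref{mono}) places both $\Phi_j(W+i\sigma)$ and $\Phi_j(W)$ between $\Phi_j(W+\varepsilon_j)$ and $\Phi_j(W-\varepsilon_j)$, where $\varepsilon_j=O(\sqrt{\delta_j})$. By (\ref{Phi}), the $L^1$-norm of their difference on the rectangle is $O(\varepsilon_j\log(1/\delta_j))$, which tends to $0$. Thus $M^*\nu$ is invariant under imaginary translations.
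\end{proof}

\begin{claim}\label{c9}
We have $\nu=0$.
\end{claim}

\begin{proof}[Proof of the claim]
We first check that the points $\delta+i\sqrt\delta$, $0<\delta<1$, stay within bounded hyperbolic distance of one $\Gamma$-orbit. Let $q$ be the fixed point of the subgroup in Claim \ref{c8}.
\begin{itemize}
\item If $q=0$, the assertion holds because the orbits of the subgroup are the curves $\re(1/w)=\mathrm{const}$.
\item If $\Gamma$ does not fix $q$, it contains two distinct parabolic one-parameter subgroups. Hence it is transitive.
\item If $\Gamma$ fixes $q\ne0$, then, as $\varphi_j(1)\to0$, some $\varphi_j$ moves the horocycles at $q$. Hence $\Gamma$ is cocompact.
\end{itemize}

The function $\Phi(t)$ is monotone and is $o(\log(1/t))$. So there are $\delta_k<k^{-2}$ with $\Phi(\delta_k/k)-\Phi(k\delta_k)\to0$. Consider the hyperbolic disc of any fixed radius about $\delta_k+i\sqrt{\delta_k}$. By (\ref{mono}), and since $R\to0$, on this disc we have $\Phi(k\delta_k)\le\Phi\le\Phi(\delta_k/k)$ for large $k$.

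Hence the pull-backs of $\nu$ by the maps $W\mapsto i\sqrt{\delta_k}+\delta_kW$ tend to $0$. By the first paragraph, they are also pull-backs of $\nu$ by a relatively compact family in $\Aut(\Pi)$. So $\nu=0$.
\end{proof}

By Weyl's lemma, $\Phi$ agrees almost everywhere with a harmonic function $\tilde\Phi$ on a half-disc at $0$. By (\ref{mono}), $\tilde\Phi$ is non-increasing in the directions $1\pm i$ near $0$. So the holomorphic function $-\partial_w\tilde\Phi$ takes its values in the sector $|\arg|\le\pi/4$. Its square has non-negative real part, and is therefore $O(1/t)$ on the real axis.

Thus $|\partial_w\tilde\Phi(t)|\lesssim t^{-1/2}$, and $\tilde\Phi(t)$ stays bounded as $t\to0$. This contradicts (\ref{Phi}) and proves Theorem \ref{T1}. \hfill$\Box$

\section*{Appendix A}

In A.1 and A.2 we use standard facts on distributional boundary values of holomorphic functions of polynomial growth; see \cite[Chapter VII]{BER}.

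\subsection*{A.1. Tangency at strictly pseudoconvex points}

\begin{lemma}\label{Ltan}
If $X$ is positive, then $\im(Xr)=0$, in the sense of distributions, on the strictly pseudoconvex part of $\partial\Omega$.
\end{lemma}

\begin{proof}
Let $q$ be a strictly pseudoconvex point. Choose holomorphic coordinates on a neighborhood $U$ of $q$ and a defining function $r$ which is strictly concave there.

We first show, by the usual H\"older estimate (cf. \cite{FR}), that for small $t$ the maps $g_{it}$ send a fixed neighborhood of $q$ in $\Omega$ into $U$. Let $\chi\geq0$ be smooth, equal to $0$ near $q$ and to $1$ near $\partial U$. For small $\varepsilon$, the function $\max(-r-\varepsilon\chi,-\varepsilon/2)$ extends by a constant to a negative plurisubharmonic function on $\Omega$. It equals $-r$ on a smaller neighborhood $U'$ of $q$.

Apply the Hopf lemma to the composition of this function with $g_{-it}$, $|t|\le1$. This gives $r(g_{it}x)\lesssim r(x)$ whenever $x$ and $g_{it}x$ lie in $U'$. Near $q$, the Kobayashi length of a vector $\xi$ is $\gtrsim|\xi|r^{-1/2}$ \cite{FR}. Hence $\|g_{it}'(x)\|\lesssim r(x)^{-1/2}$ at such points. At a fixed small depth, $g_{it}$ is close to the identity for small $t$. Integrating from that depth along normal segments proves the assertion.

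Concavity of $r$ now gives $\re\big(\partial r(x)\cdot(g_{it}x-x)\big)\ge-r(x)/2$. So the left-hand side has non-negative boundary values. By Lemma \ref{Lgrowth}, $(g_{it}-\id)/t$ converges to $iX$ with uniform polynomial growth, and therefore the boundary values converge. Letting $t\to0$ from both sides gives $\re(iXr)=0$.
\end{proof}

\subsection*{A.2. Proof of Lemma \ref{Lrefl}}
We follow the reflection method of Lewy and Pinchuk, in its smooth form \cite{NWY}. Let $L_1,\dots,L_{n-1}$ be a frame of tangential $(1,0)$-fields. By Lemma \ref{Ltan}, on the strictly pseudoconvex part of the boundary,
$$
\sum_ir_{x_i}X^i=\overline{Xr},\qquad\sum_i(\bar L_lr_{x_i})X^i=\overline{L_l(Xr)}\quad(1\le l<n).
$$
We write this system as $\mathcal MX=\overline{\mathcal N(X,X')}$, with smooth matrices $\mathcal M$ and $\mathcal N$. Within distance $c_0\varrho$ of $y$ the Levi form is at least $\varrho/2$, so $\|\mathcal M^{-1}\|\lesssim1/\varrho$ there. The boundary values are distributions in $s$ depending smoothly on $z$. Hence the system holds on the arc in which the line $y+\CC e$ meets the boundary.

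In this line, extend $\mathcal M$ and $\mathcal N$ from the arc almost holomorphically. Let $t\mapsto t^*$ be a smooth reflection in the arc, antiholomorphic to infinite order along it. On $\{|t|<c_1\varrho\}$ put $X^\sharp=X$ inside $\Omega$, and
$$
X^\sharp(t)=\mathcal M(t)^{-1}\,\overline{\big(\mathcal N(X,X')\big)(t^*)}
$$
outside $\overline\Omega$. Let $d$ denote the distance to the arc. Then $|X^\sharp|\lesssim\varrho^{-1}d^{-N}$, and off the arc $\bar\partial X^\sharp=O(\varrho^{-2}d^{\,l})$ for every $l$. The Cauchy transform $v$ of this last function over the disc is therefore $O(\varrho^{\,l})$ for every $l$.

The map $\tilde X=X^\sharp-v$ is holomorphic off the arc. Its two distributional boundary values agree, so it is holomorphic across the arc. The sub-mean value inequality for $\log|\tilde X|$ gives $|\tilde X|\lesssim\varrho^{-N-1}$ on a smaller disc. \hfill$\Box$

\subsection*{A.3. Proof of Lemma \ref{Ldrift}}
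Suppose that $c=h(0)\ne0$. Since $X(p)=0$, we have $j\ge1$. Take $\partial_w^{j-1}X^z/(j!\,c)$ as the new coordinate $w$. It is holomorphic in $\Omega$ and smooth near $p$, and its Taylor series is $\hat w$ times a unit with constant term $1$.

In the new coordinates $P(z):=f(z,0)$ is flat. The Taylor series of $X^z$ and $X^w$ are divisible by $w^j$ and $w^{j+1}$, respectively. We shall prove that $P\equiv0$ near $0$. This gives a complex curve in $\partial\Omega$ through $p$, which is a contradiction.

For $F=X^z$ or $F=X^w$, and $0\le i\le j$, put
$$
F_i(z)=\frac1{i!}\sum_{l=0}^{j+1}\frac{(-P(z))^l}{l!}\,(\partial_w^{i+l}F)(z,P(z)).
$$
The sum telescopes under $\partial/\partial\bar z$, so $|\bar\partial F_i|\lesssim|P|^{j+1}$. Let $\mathcal F$ consist of the functions $(X^z)_i$ with $i<j$ and $(X^w)_i$ with $i\le j$. All of them are flat at $0$. Define
$$
m(z)=|P(z)|+\sum_{\phi\in\mathcal F}|\phi(z)|^{1/(j+1)} .
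$$

Consider boundary points with $|s|\le m=m(z)$. At such points $w=P+s\vartheta+O(m^2)$, where $\vartheta=i+f_s(z,0)$. Taylor's formula gives $F=\sum_{i\le j}F_iw^i+O(m^{j+1})$. Therefore
$$
X^z=(X^z)_jw^j+O(m^{j+1}),\qquad X^w=O(m^{j+1}),\qquad r_z=-P_z+O(m).
$$
Put $B=P_z\,(X^z)_j$. Since $Xr$ is real on the boundary,
$$
\im\big(B\,(P+s\vartheta)^j\big)=O(m^{j+1})\qquad(|s|\le m).
$$
The left-hand side is a polynomial in $s$. Its two top coefficients give $\im(B\vartheta^j)=O(m)$ and $P\im(B\vartheta^{j-1})=O(m^2)$. As $\vartheta$ is close to $i$ and $(X^z)_j(0)=c\neq0$, we conclude that
\begin{equation}\label{grad}
|\nabla(P^2)|\lesssim m^2 .
\end{equation}

We finish with Carleman's argument. Fix a small $\varrho$ and put
$$
M_N=\sup_{0<|z|\le\varrho}m(z)\,(\varrho/|z|)^N ,
$$
which is finite by flatness. Integrating (\ref{grad}) along radii gives $|P|(\varrho/|z|)^N\lesssim\varrho^{1/2}M_N$.

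For $\phi\in\mathcal F$, the function $\tilde\phi=\phi\cdot(\varrho/z)^{N(j+1)}$ is smooth and satisfies $|\bar\partial\tilde\phi|\lesssim M_N^{j+1}$. Subtract the Cauchy transform of $\bar\partial\tilde\phi$ and apply the maximum principle. This gives $|\tilde\phi|\lesssim1+\varrho M_N^{j+1}$. Altogether,
$$
M_N\le C+C\varrho^{1/(j+1)}M_N,
$$
with $C$ independent of $N$ and $\varrho$. For small $\varrho$ the sequence $M_N$ is thus bounded. Hence $m$, and with it $P$, vanishes on $\{|z|<\varrho\}$. \hfill$\Box$

\end{document}
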